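\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\osc}{\operatorname{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{The Optimal Regularizing Effect for Nonautonomous Scalar Conservation Laws with Polynomial Flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
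\maketitle

\begin{abstract}
\noindent We determine how many derivatives bounded entropy solutions of $\partial_tu+\Div f(t,u)=0$ gain, in any space dimension, when the flux is polynomial in $u$ and smooth in $t$.
Let $\varkappa$ be the largest Newton distance of the phases $k\cdot\int_0^t\partial_uf(\tau,u)\,d\tau$, $|k|=1$.
We prove a uniform bound in $L^1_tW^{s,1}_{\rm loc}$ for every $s<1/\varkappa$, and we show that it fails for every $s>1/\varkappa$.
The time dependence can raise the exponent far above that of the frozen fluxes, and these may all be degenerate.
For autonomous polynomial fluxes the result is the exponent conjectured by Lions, Perthame and Tadmor.
The proof compares a solution with the ordered family formed by the quantiles of its translates.

\medskip
\noindent\textit{2020 MSC:} 35L65, 35B65, 35H10
\end{abstract}

\section{Introduction}
Conservation laws with a time-dependent flux describe, for instance, transport in a direction that changes with time, forced Burgers flows, and, after passing to the coordinates of a linear shear, particle segregation in avalanches \cite{GT}. These models have the form
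\begin{equation}\label{eq:cl}
\begin{cases}
\partial_tu+\Div_x f(t,u)=0, &(t,x)\in(t_0,T)\times\R^d,\\
u(t_0,x)=u_0(x), &x\in\R^d.
\end{cases}
\end{equation}
For bounded data, \eqref{eq:cl} has a unique entropy solution \cite{Kru}. If the flux is nonlinear, this solution is more regular than the data. The question is by how much.

For autonomous fluxes, Lions, Perthame and Tadmor \cite{LPT} assume that
\begin{equation}\label{eq:alpha}
|\{\xi:|\tau+k\cdot f'(\xi)|<\delta\}|\le C\delta^\alpha\qquad\text{for }|\tau|+|k|=1 .
\end{equation}
They prove $u\in W^{s,1}_{\rm loc}$ for $s<\alpha/(\alpha+2)$ and conjecture that every $s<\alpha$ is admissible. The range was extended to $s<\alpha/(2\alpha+1)$ in \cite{TT}; see also \cite{GL,GP}. Oscillating solutions show that $\alpha$ cannot be exceeded \cite{DW,Jun,CHJ}. The conjectured exponent is available in one space dimension under structural conditions on $f$ \cite{Jab,Mar}. We know of no published proof for the multidimensional Burgers equation.

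Less is known when the flux depends on the independent variables. The averaging lemmas of \cite{EKM,AGV} give a positive exponent if a condition like \eqref{eq:alpha} holds at every point. They do not identify the optimal exponent. For fluxes driven by an irregular signal, it is known that the time dependence affects the regularity \cite{GS,CG}. For a smooth time dependence, the optimal exponent does not seem to have been identified, even conjecturally.

This work has three aims. We \emph{i)} identify the optimal exponent for all fluxes that are polynomial in $u$ and smooth in $t$, \emph{ii)} prove the corresponding estimate in every dimension, and \emph{iii)} show that it is sharp for each of these fluxes. The exponent is $1/\varkappa$, where $\varkappa$ is a Newton distance in the variables $(t,u)$; see Thm.~\ref{thm:main}. The same quantity governs the decay of oscillatory integral operators in the work of Phong and Stein \cite{PS}. For $\partial_uf=(u,u^n+tu)$, for example, the exponent is $n/(2n-1)$, whereas each frozen flux has $\alpha=1/n$.

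We lift \eqref{eq:cl} to a model equation with a large symmetry group and remove its variables one at a time. The $L^1$-contraction shows that, in most small boxes, a solution hardly crosses its translates in the last variable. If it does not cross them at all, their quantiles are entropy solutions. These have bounded variation in the last variable and carry the entropy dissipation of the original solution. Several ingredients are borrowed. The lifting follows Rothschild and Stein \cite{RS}, and the symmetries extend those used for the Burgers equation in \cite{SS}. Boxes adapted to the oscillation of the solution go back to the method of intrinsic scaling \cite{DiB}. De Giorgi's iteration was applied to conservation laws by Silvestre \cite{Sil}. We obtain the required gain of integrability from a fundamental solution, as in \cite{PP}.

Section~\ref{sec:def} contains the definitions and assumptions. In Section~\ref{sec:model} we introduce the model equations and prove that their solutions are almost constant on large boxes around most points. Section~\ref{sec:reg} derives the regularity estimate and its sharpness. Examples follow in Section~\ref{sec:ex} and a conclusion in Section~\ref{sec:con}. Two auxiliary lemmas are proved in the appendix.

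\section{Definitions and assumptions}\label{sec:def}
\begin{definition}[Entropy solution]
A bounded function $u$ on an open set is an entropy subsolution if
\[
\partial_t(u-c)^++\Div_x\bigl(1_{\{u>c\}}(f(t,u)-f(t,c))\bigr)\le0\qquad\text{for all }c\in\R .
\]
Supersolutions are defined in the same way with $(c-u)^+$. An entropy solution is both.
\end{definition}

We use the following standard facts \cite{Kru,LPT,Per}. Put $\chi=1_{\{\xi<u\}}$ and $X=\partial_t+\partial_uf(t,\xi)\cdot\nabla_x$. Then $u$ is an entropy solution if and only if $X\chi=\partial_\xi m$ for a measure $m\ge0$ with bounded support in $\xi$. This \emph{dissipation measure} is linear in $\chi$. For test functions $\psi(t,x)$ we have
\begin{equation}\label{eq:m}
\int\psi\,dm(\cdot,\xi)=\iint\!\!\int_\xi^\infty\chi\,X\psi\,d\zeta\,dx\,dt=\iint\!\!\int_{-\infty}^\xi(1-\chi)\,X\psi\,d\zeta\,dx\,dt .
\end{equation}
For two entropy solutions, the \emph{crossing measure}
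\begin{equation}\label{eq:cross}
\mu[u,v]=-\partial_t|u-v|-\Div_x\bigl(\sgn(u-v)(f(t,u)-f(t,v))\bigr)
\end{equation}
is nonnegative. This yields the $L^1$-contraction and the comparison principle on cones of dependence. Finally, if $u$ and $v$ are periodic solutions for the fluxes $f$ and $g$, then \cite{BP,KR}
\begin{equation}\label{eq:stab}
\|u(t)-v(t)\|_{L^1}\le\|u(t_1)-v(t_1)\|_{L^1}+C(t-t_1)\,\|\partial_uf-\partial_ug\|_\infty\,\mathrm{TV}(v(t_1)).
\end{equation}

\begin{assumption}\label{asm}
We assume that $0\le t_0<T$ and:
\begin{itemize}
\item[$(f)$] $f(t,u)=\sum_{n=1}^{J+1}b_n(t)u^n$ with $b_n\in C^\infty([0,T];\R^d)$.
\item[$(u_0)$] $|u_0|\le1$.
\end{itemize}
\end{assumption}
Any other bound on $u_0$ reduces to $(u_0)$ by rescaling $u$.

\begin{definition}[Newton distance]
Let $\Phi(t,\xi)=\int_0^t\partial_uf(\tau,\xi)\,d\tau$. The Newton polygon at $(t,\xi,k)$ is the convex hull of the quadrants $(i,j)+[0,\infty)^2$ with
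\[
i,j\ge1\quad\text{and}\quad k\cdot\partial_t^i\partial_\xi^j\Phi(t,\xi)\ne0 .
\]
Its Newton distance is the smallest $h$ such that $(h,h)$ belongs to it, and is $\infty$ if the polygon is empty. We denote by $\varkappa\in[1,\infty]$ the supremum of the Newton distances over $t\in[0,T]$, $|\xi|\le1$ and $|k|=1$.
\end{definition}

\begin{remark}\label{rem:width}
Let $\varkappa<\infty$. At each $(t,\xi,k)$ there are two index pairs with nonzero coefficients which have a convex combination that is componentwise at most $(\varkappa,\varkappa)$. The same pairs work nearby. By compactness, we may take $i\le I_0$ and both coefficients at least $2c_0>0$ in modulus. Hence
\begin{equation}\label{eq:width}
\max_{1\le i\le I_0,\ 1\le j\le J}L^i\delta^j\,|k\cdot\partial_t^i\partial_\xi^j\Phi(t,\xi)|\ge c_0(L\delta)^\varkappa\qquad\text{for all }\delta,L\in(0,1].
\end{equation}
The inequality persists if these finitely many derivatives of $\Phi$ are changed by at most $c_0$.
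\end{remark}

\section{A class of model equations}\label{sec:model}
Let $\Sigma$ be a finite set of pairs of positive integers which contains, with $(i,j)$, all $(i',j')$ with $1\le i'\le i$ and $1\le j'\le j$. Let $E=\R^\Sigma$, with basis $e_{ij}$, and put $\Gamma(t,\xi)=\sum_\Sigma t^i\xi^je_{ij}$. The \emph{model equation} on $\R\times E$ is
\begin{equation}\label{eq:model}
\partial_tu+\sum_{(i,j)\in\Sigma}i\,t^{i-1}\,\partial_{x_{ij}}\frac{u^{j+1}}{j+1}=0,\qquad\text{so that}\quad X=\partial_t+\partial_t\Gamma\cdot\nabla_x .
\end{equation}
In this section a solution means an entropy solution of \eqref{eq:model}. We write $z=(t,x)$. The constants $c$, $C$ and those in $\lesssim$ may depend on $\Sigma$ and on an exponent $\eps$. Other dependences are indicated.

For $z_0=(t_0,x_0)$, $\xi_0\in\R$ and $\delta,L>0$, define a linear map $A=A(t_0,\xi_0,\delta,L)$ of $E$ by
\begin{equation}\label{eq:A}
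Ae_{ij}=\frac{L^i\delta^j}{i!\,j!}\,\partial_t^i\partial_\xi^j\Gamma(t_0,\xi_0).
\end{equation}
It is triangular, with diagonal entries $L^i\delta^j$. Let $\Theta=\Theta(z_0,\xi_0,\delta,L)$ be the map
\[
\Theta(t,x,\xi)=\bigl(t_0+Lt,\ x_0+\Gamma(t_0+Lt,\xi_0)-\Gamma(t_0,\xi_0)+Ax,\ \xi_0+\delta\xi\bigr).
\]
It is the only map of the form $(t_0+Lt,\gamma(t)+A'x,\xi_0+\delta\xi)$, with $A'$ linear, that sends the origin to $(z_0,\xi_0)$ and integral curves of $X$ to integral curves of $X$. Therefore
\begin{equation}\label{eq:comp}
\Theta(p,\delta,L)\circ\Theta(p',\delta',L')=\Theta\bigl(\Theta(p,\delta,L)p',\ \delta\delta',\ LL'\bigr).
\end{equation}
We also let $\Theta$ act on $z$ alone. If $u$ is a solution, so is $u^\Theta=(u\circ\Theta-\xi_0)/\delta$. Its dissipation measure $m^\Theta$ satisfies
\begin{equation}\label{eq:mscale}
\frac{m^\Theta(U\times\R)}{|U|}=\frac L{\delta^2}\,\frac{m(\Theta(U)\times\R)}{|\Theta(U)|}.
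\end{equation}
Crossing measures scale in the same way, with the factor $L/\delta$.

Put $B_r=\{|t|<r,\ |x_{ij}|<r^i\}$ and $Q(z,\xi,\delta,L)=\Theta(z,\xi,\delta,L)(B_1)$. These boxes increase with $\delta$ and $L$, and $\Theta(z,\xi,\delta,L)(B_r)=Q(z,\xi,\delta,rL)$. We often use the following fact, together with its rescaled versions given by \eqref{eq:comp}.
\begin{itemize}
\item[(G)] Let $z\in B_M$, $|\xi|\le M$ and $1/M\le\delta\le M$. Then $B_M\subset Q(z,\xi,\delta,C_M)$, and for $L\le1$ the box $Q(z,\xi,\delta,L)$ lies within distance $C_ML$ of $z$.
\end{itemize}

\begin{definition}[Flatness]
A solution $u$ is $(\delta,L)$-flat at a Lebesgue point $z$ if $Q(z,u(z),\delta,L)$ lies in its domain and $|u-u(z)|\le\delta$ a.e.\ in this box. We denote by $\beta(u;\delta,L;U)$ the measure of the set of $z\in U$ at which this fails, and we omit $U$ if $U=B_{1/2}$. Let $\cS$ be the set of solutions on $B_1$ with $|u|\le1$.
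\end{definition}

By \eqref{eq:comp}, $u^\Theta$ is $(\delta',L')$-flat at $z$ if and only if $u$ is $(\delta\delta',LL')$-flat at $\Theta z$. Our first main result is the following.

\begin{theorem}[Flatness estimate]\label{thm:flat}
For every $\eps\in(0,\frac12)$ there is a constant $C$ such that
\[
\beta(u;\delta,L)\le C\,\delta^{-2\eps}L^{1-\eps}\qquad\text{for all }u\in\cS\text{ and }\delta,L\in(0,1].
\]
\end{theorem}
The point is that the constant hardly depends on the amplitude $\delta$.

\subsection{Proof of the flatness estimate}
We assume $\Sigma\neq\emptyset$ and collect the auxiliary results first. All estimates of $\beta$ are trivial for $L\ge c$, so we take $L$ small whenever this is convenient. The first two lemmas are proved in the appendix.

\begin{lemma}[Compactness and $L^\infty$-bound]\label{lem:DG}
The set $\cS$ is compact in $L^1(B_1)$. Moreover, for $M,\gamma>0$ there is $\eta>0$ with the following property. If $u$ is a solution on $B_1$ with $|u|\le M$ and $|\{u>a\}|\le\eta$, then $u\le a+\gamma$ a.e.\ in $B_{1/2}$. The same holds from below.
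\end{lemma}

\begin{lemma}[Order statistics]\label{lem:order}
Let $u_1,\dots,u_n$ be solutions with $\mu[u_k,u_l]=0$ for all $k,l$. Then, for each $l$, the $l$-th largest of $u_1(z),\dots,u_n(z)$ is a solution.
\end{lemma}

We call a lower semicontinuous functional $D:\cS\to[0,\infty]$ a \emph{defect}. An example is $D(u)=m(B_1\times\R)$.

\begin{lemma}[Stability]\label{lem:stab}
Let $D$ be a defect and fix $\delta,L,b>0$. Suppose that $\beta(u;\delta,L)\le b$ whenever $D(u)=0$. Then there is $\eta>0$ such that $\beta(u;2\delta,cL)\le2b$ whenever $D(u)\le\eta$. Here $c$ depends only on $\Sigma$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $u_n$ with $D(u_n)\to0$. We may assume that $u_n\to u$ a.e., and then $D(u)=0$. Let $u$ be $(\delta,L)$-flat at $z$, let $u_n(z)\to u(z)$, and put $\Theta=\Theta(z,u(z),\delta,L)$. For large $n$ we have $|u_n^\Theta(0)|\le\frac12$, and Lem.~\ref{lem:DG} gives $|u_n^\Theta|\le\frac32$ on $B_{1/2}$. By (G), $u_n$ is $(2\delta,cL)$-flat at $z$. Hence $\limsup\beta(u_n;2\delta,cL)\le b$, a contradiction.
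\end{proof}

\begin{lemma}[Solutions without dissipation]\label{lem:free}
If $u\in\cS$ and $m=0$, then $\beta(u;\delta,L)\lesssim L$ for $\delta,L\in(0,1]$.
\end{lemma}
\begin{proof}
Let $\cK$ be the closure of the set of vectors $\int_0^1\partial_\xi\Gamma(\tau(\xi),\xi)\,d\xi$, where $\tau$ is a step function with values in $[-1,1]$. It contains $0$. It is convex, since two step functions can be finely interlaced. It lies in no hyperplane, since $k\cdot\partial_\xi\Gamma\equiv0$ implies $k=0$. Hence $\cK$ contains a ball, of radius $r_0$ say.

Fix $|t_0|<\frac12$. Put $\gamma=\delta/2$, take $\xi_0\in\gamma\Z\cap[-2,2]$, and let $A=A(t_0,\xi_0,\gamma,\tau_0)$ with a small constant $\tau_0$. Let $E_\xi=\{x:u(t_0,x)>\xi\}$. Since $X\chi=0$, each superlevel set is translated along its characteristics, and these sets remain nested. Thus, for $\xi>\zeta$ and $|\tau|\le\tau_0$,
\[
E_\xi+\bigl[\Gamma(t_0+\tau,\xi)-\Gamma(t_0,\xi)\bigr]-\bigl[\Gamma(t_0+\tau,\zeta)-\Gamma(t_0,\zeta)\bigr]\subset E_\zeta .
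\]
This holds up to null sets, away from the boundary. Let $P$ be the spatial section of $B_{3/4}$. Chaining these inclusions through intermediate levels gives
\[
(E_{\xi_0+\gamma}\cap P)+Ah\subset E_{\xi_0}\qquad\text{for all }h\in\cK .
\]
Let $S$ be the essential closure of $E_{\xi_0+\gamma}\cap P$. For small $\lambda$ and $1\le n\le1/\lambda$, put $S_n=S+n\lambda A(\operatorname{int}\cK)$. These sets increase with $n$ and lie within distance $C\gamma$ of $P$. Up to null sets, $E_{\xi_0+\gamma}\cap P\subset S_n\subset E_{\xi_0}$. Hence, for some $n$,
\[
|S_{n+1}\setminus S_n|\lesssim\lambda(W+\gamma),\qquad W=|\{x\in P:\xi_0<u(t_0,x)\le\xi_0+\gamma\}| .
\]
The set $S_{n+1}$ contains a translate of $S_n+A\{|h|<\lambda r_0\}$, and $S\subset\overline{S_n}$. Comparing volumes, we obtain
\begin{equation}\label{eq:layer}
\bigl|\bigl(S+A\{|h|<\lambda r_0\}\bigr)\setminus E_{\xi_0}\bigr|\lesssim\lambda(W+\gamma).
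\end{equation}

Now let $z=(t_0,x)\in B_{1/2}$, and suppose that $u>u(z)+\delta$ on a subset of $Q(z,u(z),\delta,L)$ of positive measure. Choose $\xi_0$ with $u(z)\le\xi_0<u(z)+\gamma$. Follow the characteristics of level $\xi_0+\gamma$ from this subset to the time $t_0$. By (G), $x$ belongs to the set in \eqref{eq:layer} with $\lambda=CL$. The sum of $W+\gamma$ over $\xi_0$ is bounded, so these $x$ have measure $\lesssim L$. Values below $u(z)-\delta$ are treated in the same way, with sublevel sets. We conclude by integrating in $t_0$.
\end{proof}

\begin{lemma}[Fixed amplitude]\label{lem:base}
For $\delta\in(0,1]$ and $\eps>0$ there is $C_\delta$ such that $\beta(u;\delta',L)\le C_\delta L^{1-\eps}$ for all $u\in\cS$, $\delta'\in[\delta,1]$ and $L\in(0,1]$.
\end{lemma}
\begin{proof}
Let $O(u,L)$ be the set of $z$ for which the essential oscillation of $u$ on $Q(z,0,1,L)$ exceeds $\delta$. For small $L$, put $F(L)=\sup_{u\in\cS}|O(u,L)\cap B_{1/2}|$. By (G) it suffices to prove $F(L)\le C_\delta L^{1-\eps}$.

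Again by (G), $u$ is not $(\delta/2,C_\delta\theta)$-flat at the points of $O(u,\theta)$. So Lem.~\ref{lem:free} and Lem.~\ref{lem:stab} give, for each small $\theta$, a number $\eta>0$ such that
\[
|O(u,\theta)\cap B_{1/2}|\le C_\delta\theta\qquad\text{whenever }m(B_1\times\R)\le\eta .
\]
Cover $B_{1/2}$ by sets $\Theta_l(B_{1/2})$, where $\Theta_l=\Theta(z_l,0,1,L)$ and the boxes $\Theta_l(B_1)\subset B_{3/4}$ have bounded overlap. By \eqref{eq:m}, $m(B_{3/4}\times\R)\lesssim1$. Hence, by \eqref{eq:mscale}, the boxes with $m^{\Theta_l}(B_1\times\R)>\eta$ have total volume $\lesssim L/\eta$.

If $\Theta_l(B_{1/2})$ meets $O(u,\theta L)$, then $\Theta_l(B_1)\subset O(u,CL)$. Covering $B_{3/4}$ by finitely many boxes of fixed size, we see that such boxes have total volume $\lesssim F(C'L)$. Consequently,
\[
F(\theta L)\le C_\delta\,\theta\,F(C'L)+CL/\eta .
\]
Choose $\theta$ so small that $C_\delta\theta\le\frac12(\theta/C')^{1-\eps}$, and iterate.
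\end{proof}

Next, we cover the domain by maximal boxes on which $u$ is almost constant. We call $\Theta=\Theta(z,\xi,\delta,L)$ a \emph{$(\delta,L)$-cell} of $u$ with center $z$ if $\Theta(B_2)\subset B_{3/4}$ and $|u^\Theta|\le1$ a.e.\ in $B_2$. The center need not be a Lebesgue point.

\begin{lemma}[Covering]\label{lem:cover}
Let $u\in\cS$, $\delta\le1$, and let $\lambda$ be a power of $2$. Let $G_\lambda$ be the set of $z\in B_{1/2}$ for which $\lambda$ is the largest power of $2$ such that $z$ is the center of a $(\delta,\lambda)$-cell. Then there are finitely many $(\delta,\lambda)$-cells $\Theta_k$ such that the sets $\Theta_k(B_{1/2})$ cover $G_\lambda$, the sets $\Theta_k(B_2)$ have overlap at most $C_0=C_0(\Sigma)$, and
\[
\sum_k|\Theta_k(B_2)|\lesssim\beta(u;\delta,C\lambda;B_{3/4})+\lambda .
\]
\end{lemma}
\begin{proof}
If the boxes of two $(\delta,\lambda)$-cells $\Theta,\Theta'$ meet, their levels differ by at most $2\delta$. Hence $\Theta^{-1}\Theta'=\Theta(p,1,1)$ with $p$ in a fixed compact set. Choose a maximal family of cells with centers $z_k\in G_\lambda$ for which the sets $\Theta_k(B_c)$ are disjoint, with $c$ small. All these sets have the same volume. The covering and overlap properties follow from (G).

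Suppose that $u$ is $(\delta,C\lambda)$-flat at some $z\in\Theta_k(B_1)$. For large $C$, (G) gives $|u-u(z)|\le\delta$ on $Q(z_k,u(z),\delta,4\lambda)$. If $\lambda\le c$, this box lies in $B_{3/4}$, so $z_k$ is the center of a $(\delta,2\lambda)$-cell. This contradicts $z_k\in G_\lambda$, and the volume bound follows. For $\lambda>c$ the bound is trivial.
\end{proof}

Let $\cD\subset\cS$ be a class with a weight $\varpi:\cD\to[1,\infty)$. We call it \emph{stable} if $u^\Theta\in\cD$ and $\varpi(u^\Theta)\le C_\Theta\varpi(u)$ for all $u\in\cD$ and all $\Theta=\Theta(z,0,1,L)$ with $\Theta(B_1)\subset B_1$. For fixed $\eps$, put
\[
Z(\delta)=1+\sup_{u\in\cD,\ L\le1}\frac{\beta(u;\delta,L)}{\varpi(u)L^{1-\eps}},\qquad
M(\delta)=\sup_{\delta\le\delta'\le1}(\delta')^{2\eps}Z(\delta').
\]
Both are finite by Lem.~\ref{lem:base}. We call $\cD$ \emph{regular} if $M$ is bounded for every $\eps\in(0,\frac12)$. Unless stated otherwise, $\varpi=1$. Thus Thm.~\ref{thm:flat} says that $\cS$ is regular. For a stable class and a compact set $K\subset B_1$, a finite covering of $K$ gives
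\begin{equation}\label{eq:local}
\beta(u;\delta,L;K)\le C_K\,\varpi(u)Z(\delta)L^{1-\eps}\qquad\text{for all }L>0 .
\end{equation}

\begin{corollary}[Dissipation in flat boxes]\label{cor:diss}
Let $\cD$ be stable and regular, $u\in\cD$, $\delta,L\le1$, and let $K\subset B_1$ be compact. Let $K'$ be the set of $z\in K$ such that, for some $\xi$, we have $|u-\xi|\le\delta$ a.e.\ in $Q(z,\xi,\delta,L)\subset B_1$. Then
\[
m(K'\times\R)\le C_K\,\varpi(u)\,\delta^{2-2\eps}L^{-\eps}.
\]
\end{corollary}
\begin{proof}
By stability we may assume that $K\subset B_{1/2}$. Then $K'$ is covered by the sets $G_\lambda$ with $\lambda\ge cL$. By \eqref{eq:m} and \eqref{eq:mscale}, every $(\delta,\lambda)$-cell satisfies $m(\Theta(B_1)\times\R)\lesssim\delta^2|\Theta(B_2)|/\lambda$. Apply Lem.~\ref{lem:cover} and \eqref{eq:local}, and sum over $\lambda$.
\end{proof}

The next result transfers regularity from one class to another. We will use it three times.

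\begin{proposition}[Iteration]\label{prop:iter}
Let $\cD$ be stable, and let $D$ be a defect for which $\{D=0\}$ is regular. Suppose that, for all $\eps$ and $\eta>0$, there is $C_\eta$ with the following property. For $u\in\cD$, $\delta\le\frac14$, $L\le c$, and any family of $(\delta,L)$-cells $\Theta_k$ of $u$ with overlap at most $C_0$ and with $D(u^{\Theta_k})>\eta$, we have
\begin{equation}\label{eq:far}
\sum_k|\Theta_k(B_2)|\le C_\eta\,\varpi(u)\,\delta^{-2\eps}L^{1-\eps}\bigl(1+L\,M(\delta)\bigr).
\end{equation}
Then $\cD$ is regular.
\end{proposition}
\begin{proof}
Fix $\eps$ and a large number $N$. We claim that there are $C_1$, independent of $N$, and $\eta=\eta(N)>0$ such that, for all $v\in\cS$ and $L\le1$,
\begin{equation}\label{eq:onestep}
\beta(v;1/N,L)\le L^{1-\eps/2}\cdot
\begin{cases}C_1N^\eps&\text{if }D(v)\le\eta,\\ C_N&\text{in any case.}\end{cases}
\end{equation}
The second bound is Lem.~\ref{lem:base}. The same lemma, with exponent $\eps/4$, gives the first bound for $L\le L_0(N)$. It remains to treat finitely many dyadic values of $L$. For these we use Lem.~\ref{lem:stab} and the regularity of $\{D=0\}$ with exponent $\eps/2$.

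Let $u\in\cD$ and $\delta\le\frac14$. A point of $B_{1/2}$ at which $u$ is $(\delta,4L)$-flat belongs to some $G_\lambda$ with $\lambda\ge L$. With the cells $\Theta_{\lambda,k}$ of Lem.~\ref{lem:cover}, we therefore have
\[
\beta(u;\delta/N,L)\le\beta(u;\delta,4L)+C\sum_{\lambda\ge L}\sum_k|\Theta_{\lambda,k}(B_2)|\;\beta\bigl(u^{\Theta_{\lambda,k}};1/N,L/\lambda\bigr).
\]
By Lem.~\ref{lem:cover} and \eqref{eq:local}, the cells of size $\lambda$ have total volume $\lesssim\varpi(u)Z(\delta)\lambda^{1-\eps}$. For the cells with defect larger than $\eta$, we use \eqref{eq:far} if $\lambda\le\lambda_0$ and the bound $C\lambda^{1-\eps}/\lambda_0$ otherwise. Here $\lambda_0$ is a small parameter. Since $\sum_{\lambda\ge L}(L/\lambda)^{1-\eps/2}\lambda^{1-\eps}\lesssim L^{1-\eps}$, inserting \eqref{eq:onestep} gives
\[
Z(\delta/N)\le C_2N^\eps Z(\delta)+C_N'\,\delta^{-2\eps}\bigl(\lambda_0^{-1}+\lambda_0M(\delta)\bigr),
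\]
with $C_2$ independent of $N$. Choose $N$ with $C_2N^{-\eps}\le\frac14$, and then $\lambda_0$ with $C_N'\lambda_0\le\frac14$. It follows that $(\delta/N)^{2\eps}Z(\delta/N)\le\frac12M(\delta)+C$ for all $\delta\le\frac14$. Hence $M$ is bounded.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:flat}]
We argue by induction on the cardinality of $\Sigma$. For $\Sigma=\emptyset$ all solutions are constant. Otherwise, let $j$ be the largest second index in $\Sigma$, let $i$ be the largest index with $(i,j)\in\Sigma$, and put $e=e_{ij}$. By \eqref{eq:A},
\begin{equation}\label{eq:e}
Ae=L^i\delta^je,\qquad Ae_{1j}=L\delta^jh(t_0),\qquad\text{where }h(t)=\sum_{l=1}^il\,t^{l-1}e_{lj}.
\end{equation}
Both vectors are independent of $\xi_0$. We write $u_s=u(\cdot+se)$.

\smallskip
\emph{Step 1: Solutions of bounded variation in the direction $e$.}
Let $D(u)=|\partial_eu|(B_1)$, and let $\cD_1=\{D<\infty\}$ with the weight $\varpi=1+D$. This class is stable. If $D(u)=0$, then $u$ solves the model equation for $\Sigma\setminus\{(i,j)\}$, and the projection along $e$ maps boxes to boxes. So $\{D=0\}$ is regular by the induction hypothesis. For a $(\delta,L)$-cell, \eqref{eq:e} gives
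\[
D(u^\Theta)\lesssim L^i\delta^{j-1}\,\frac{|\partial_eu|(\Theta(B_1))}{|\Theta(B_2)|}.
\]
The sum in \eqref{eq:far} is therefore $\lesssim L\varpi(u)/\eta$. By Prop.~\ref{prop:iter}, $\cD_1$ is regular.

\smallskip
\emph{Step 2: Solutions that do not cross their translates.}
Let $\cD_2$ be the class of $u\in\cS$ with $\mu[u,u_s]=0$ on $B_1\cap(B_1-se)$ for all $s$. It is stable. We verify \eqref{eq:far} for the defect $m(B_1\times\R)$, whose zero set is regular by Lem.~\ref{lem:free}.

Let $u\in\cD_2$, and let $\langle\cdot\rangle$ denote the average over $|s|<s_0$, where $s_0$ is a small constant. On $B_{7/8}$, define
\[
g(z,\xi)=\langle1_{\{\xi<u_s(z)\}}\rangle,\qquad U_\theta(z)=\sup\{\xi:g(z,\xi)>\theta\},\quad0<\theta<1 .
\]
The quantiles $U_\theta$ decrease with $\theta$. For each $z$, the distribution of $\theta\mapsto U_\theta(z)$ is that of $s\mapsto u_s(z)$. If $\tilde g$ is another such function, with quantiles $\tilde U_\theta$, then
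\begin{equation}\label{eq:quant}
\int_0^1|U_\theta-\tilde U_\theta|\,d\theta=\int_\R|g-\tilde g|\,d\xi .
\end{equation}
Approximate the average by Riemann sums. By Lem.~\ref{lem:order} and \eqref{eq:quant}, $U_\theta$ is a solution for a.e.\ $\theta$. Since \eqref{eq:m} is linear in $\chi$, its dissipation measure $m_\theta$ satisfies
\begin{equation}\label{eq:mtheta}
\int_0^1m_\theta\,d\theta=\langle m(\cdot+se)\rangle .
\end{equation}
Moreover, $g$ is Lipschitz continuous in the direction $e$. So \eqref{eq:quant} and Fatou's lemma give $\int_0^1|\partial_eU_\theta|(B_{7/8})\,d\theta\lesssim1$. After a fixed rescaling, Step~1 applies to $U_\theta$, with weights whose integral over $\theta$ is bounded.

Fix $\delta$, $L$ and $\eta$. For $p=(z,\xi)$, write $\Theta_p=\Theta(p,\delta,L)$. We call $p$ \emph{active} if $z\in B_{3/4}$ and
\[
|u^{\Theta_p}|\le2\ \text{ on }B_{3/2},\qquad m^{\Theta_p}(B_{5/4}\times\R)>\eta .
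\]
For each cell in \eqref{eq:far}, all points of $\Theta_k(B_c\times(-c,c))$ are active if $c$ is small. Hence, by Fubini's theorem,
\begin{equation}\label{eq:active}
\delta\sum_k|\Theta_k(B_2)|\lesssim\int\phi(p)\,dp,\qquad\text{where }\phi(p)=\langle1_{\{p+se\text{ is active}\}}\rangle .
\end{equation}
Here only points $p$ with $z$ in a fixed compact subset of $B_{7/8}$ contribute.

Fix such a point $p$ and put $V_\theta=U_\theta^{\Theta_p}$. By (G) there is $C_3$ such that, if $V_\theta$ is $(1,C_3)$-flat at $z'\in B_{3/2}$ and $|V_\theta(z')|\le3$, then $|V_\theta-V_\theta(z')|\le1$ on $B_{3/2}$. Let
\[
N_\theta(p)=\{z'\in B_{3/2}:\ |V_\theta(z')|\le3\text{ and }V_\theta\text{ is not }(1,C_3)\text{-flat at }z'\}.
\]
We call $\theta$ \emph{tame} if $|V_\theta|\le4$ on $B_{3/2}$. We claim that, for $\eta\le1$,
\begin{equation}\label{eq:transfer}
\eta\,\phi(p)\lesssim\int_0^1|N_\theta(p)|\,d\theta+\int_{\{\theta\text{ tame}\}}m_\theta^{\Theta_p}(B_{5/4}\times\R)\,d\theta .
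\end{equation}
There are two cases.
\begin{enumerate}
\item Some $V_\theta$ has $\operatorname{ess\,sup}V_\theta>3$ and $\operatorname{ess\,inf}V_\theta<-3$ on $B_{3/2}$. Since the quantiles are ordered, none of them satisfies $|V_\theta|\le3$ on $B_{3/2}$. Thus $|V_\theta(z')|\le2$ implies $z'\in N_\theta(p)$. For a.e.\ $z'\in B_{3/2}$, the set of $\theta$ with $|V_\theta(z')|\le2$ has measure at least $\phi(p)$. This proves \eqref{eq:transfer}.
\item Every $V_\theta$ satisfies $V_\theta\le3$ or $V_\theta\ge-3$ on $B_{3/2}$. By \eqref{eq:mtheta},
\[
\eta\,\phi(p)\le\int_0^1m_\theta^{\Theta_p}(B_{5/4}\times[-2,2])\,d\theta .
\]
Use the first formula in \eqref{eq:m} if $V_\theta\le3$, and the second if $V_\theta\ge-3$. In both situations only levels in $[-3,3]$ occur, and the integrand is $\lesssim|\{z'\in B_{3/2}:|V_\theta(z')|\le3\}|$. If $\theta$ is not tame, this set coincides with $N_\theta(p)$ up to a null set. This proves \eqref{eq:transfer} again.
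\end{enumerate}

We now integrate \eqref{eq:transfer} over $p$. Fix $\theta$ and a point $w$ in the original coordinates. By (G), the set of $p$ with $w\in\Theta_p(N_\theta(p))$ has measure $\lesssim\delta|\Theta_p(B_1)|$. It is empty if $U_\theta$ is $(\delta,C_3L)$-flat at $w$. By Step~1, the first term in \eqref{eq:transfer} therefore contributes $\lesssim\delta^{1-2\eps}L^{1-\eps}$.

The set of $p$ for which $\theta$ is tame and $w\in\Theta_p(B_{5/4})$ also has measure $\lesssim\delta|\Theta_p(B_1)|$, because the levels of these $p$ differ by at most $8\delta$. If it is not empty, then $|U_\theta-\xi|\le4\delta$ on $Q(w,\xi,4\delta,cL)$ for some $\xi$. By \eqref{eq:mscale} and Cor.~\ref{cor:diss}, the second term contributes
\[
\lesssim\delta\cdot\frac L{\delta^2}\cdot\delta^{2-2\eps}L^{-\eps}=\delta^{1-2\eps}L^{1-\eps}.
\]
Together with \eqref{eq:active}, this gives \eqref{eq:far}. Hence $\cD_2$ is regular.

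\smallskip
\emph{Step 3: General solutions.}
We take $\cD=\cS$ and
\[
D(u)=\int_{-2}^2\mu[u,u_s]\bigl(B_1\cap(B_1-se)\bigr)\,ds .
\]
This is a defect by Fatou's lemma. Its zero set is $\cD_2$, because $\mu[u,u_s]$ is weakly continuous in $s$. By \eqref{eq:e}, the shift $se$ in any $(\delta,L)$-cell corresponds to the same shift $sL^i\delta^je$ of $u$. We use the scaling of crossing measures and test \eqref{eq:cross} with a fixed cutoff. This gives
\begin{equation}\label{eq:budget}
\eta\sum_k|\Theta_k(B_2)|\lesssim\frac L\delta\sup_{|s|\le2L\delta^j}\mu[u,u_s](B_{3/4})\lesssim\frac L\delta\sup_{|s|\le2L\delta^j}\|u_s-u\|_{L^1(B_{4/5})}.
\end{equation}

Flatness controls shifts of this length only in the direction $h(t)$. We recover the direction $e$ by applying the $L^1$-contraction from $i$ different times. Cover $B_{4/5}$ by finitely many cylinders $(t_*,t_*+\rho)\times\{|x-x_*|<\rho\}$, where $\rho$ is a small constant. For one of them, put $P=\{|x-x_*|<C\rho\}$, where $C$ exceeds a suitable multiple of the speed of propagation. We take $\rho$ so small that $(t_*-\rho,t_*+\rho)\times P\subset B_{9/10}$.

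Let $|\sigma|\le C_4L\delta^j$, with $C_4$ chosen below. By \eqref{eq:e}, if $u$ is $(\delta',2C_4L(\delta/\delta')^j)$-flat at $(t,x)$ and $(t,x+\sigma h(t))$ is a Lebesgue point, then $|u(t,x+\sigma h(t))-u(t,x)|\le\delta'$. Hence, for a.e.\ $t$ and all such $\sigma$,
\[
\int_P|u(t,x+\sigma h(t))-u(t,x)|\,dx\le H(t),
\]
where, by \eqref{eq:local} and $j\ge1$,
\[
\int_{t_*-\rho}^{t_*}H\,dt\lesssim\delta+\int_\delta^1\Bigl(\frac{L\delta}{\delta'}\Bigr)^{1-\eps}Z(\delta')\,d\delta'\lesssim\delta+L^{1-\eps}\delta^{1-2\eps}M(\delta).
\]
Choose times $t_1,\dots,t_i\in(t_*-\rho,t_*)$, at mutual distance at least $\rho/(2i)$, such that $H(t_l)\lesssim\int H\,dt$. By the Vandermonde determinant, $e=\sum_l\sigma_lh(t_l)$ with $|\sigma_l|\le C_4/2$, where $C_4$ depends only on $\rho$ and $\Sigma$. Apply the $L^1$-contraction, starting at $t_l$, to $u$ and its translate by $s\sigma_lh(t_l)$. Summing over $l$ and over the cylinders gives
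\[
\|u_s-u\|_{L^1(B_{4/5})}\lesssim\delta+L^{1-\eps}\delta^{1-2\eps}M(\delta)\qquad\text{for }|s|\le2L\delta^j .
\]
The right-hand side of \eqref{eq:budget} is therefore $\lesssim L+L^{2-\eps}\delta^{-2\eps}M(\delta)$. This is \eqref{eq:far}, and Prop.~\ref{prop:iter} shows that $\cS$ is regular.
\end{proof}

\section{Regularity estimate}\label{sec:reg}
We return to \eqref{eq:cl}. For a function $u$ that is periodic in $x$, with a fixed period, let
\[
\omega(r,t)=\sup_{|y|\le r}\|u(t,\cdot+y)-u(t,\cdot)\|_{L^1},
\]
where the norm is taken over one period cell. For an entropy solution, $\omega$ is nonincreasing in $t$. We first consider fluxes that are also polynomial in $t$.

\begin{proposition}\label{prop:poly}
Let $f$ be a polynomial of degree less than $I$ in $t$ and at most $J+1$ in $u$, and let \eqref{eq:width} hold for $t$ in an interval $(t_1,t_2)$ of length at most $1$. Then every periodic entropy solution on $(t_1,t_2)\times\R^d$ with $|u|\le1$ satisfies
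\[
\int_{t_1}^{t_2}\omega(r,t)\,dt\le Cr^{(1-2\eps)/\varkappa}\qquad\text{for }0<r\le1 .
\]
The constant depends only on $I,J,c_0,\varkappa,\eps$ and the period cell.
\end{proposition}
\begin{proof}
Take $\Sigma=\{1,\dots,I\}\times\{1,\dots,J\}$. There is a linear map $\pi:E\to\R^d$ with $\Phi(t,\xi)=\Phi(t,0)+\pi\Gamma(t,\xi)$. For every $y\in\R^d$, the function
\[
u^y(t,x)=u\bigl(t,y+\Phi(t,0)+\pi x\bigr)
\]
solves \eqref{eq:model}, as the kinetic formulation shows. Whether $u^y$ is $(\delta,L)$-flat at $(t,x)$ depends only on $t$ and on the point $y+\Phi(t,0)+\pi x$. In this way, flatness is defined at the points of $(t_1,t_2)\times\R^d$.

Cover $(t_1,t_2)$ by intervals $|t-\tau_l|<\rho_l/2$ whose doubles lie in $(t_1,t_2)$, with dyadic $\rho_l$ and boundedly many intervals of each length. Apply Thm.~\ref{thm:flat} to $u^y$ rescaled by $\Theta((\tau_l,0),0,1,\rho_l)$, and average over $y$. The points of a period cell at which $(\delta,L)$-flatness fails have total measure
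\[
\lesssim\sum_l\rho_l\,\delta^{-2\eps}(L/\rho_l)^{1-\eps}\lesssim\delta^{-2\eps}L^{1-\eps}.
\]
By \eqref{eq:A}, $\pi Ae_{ij}=L^i\delta^j\partial_t^i\partial_\xi^j\Phi/(i!\,j!)$. So \eqref{eq:width} shows that the image of the unit cube under $\pi A$ contains the ball of radius $c(L\delta)^\varkappa$ around the origin.

Choose $L=Cr^{1/\varkappa}/\delta$, where $Cr^{1/\varkappa}\le\delta\le1$. At a flat point $(t,y)$ we then have $|u(t,y')-u(t,y)|\le\delta$ for all Lebesgue points $(t,y')$ with $|y'-y|\le r$. Integrating over $\delta$ yields
\[
\int_{t_1}^{t_2}\omega(r,t)\,dt\lesssim r^{1/\varkappa}+r^{(1-\eps)/\varkappa}\int_{r^{1/\varkappa}}^1\delta^{-1-\eps}\,d\delta\lesssim r^{(1-2\eps)/\varkappa}.\qedhere
\]
\end{proof}

We can now prove the second main result.

\begin{theorem}[Optimal regularizing effect]\label{thm:main}
Let Asm.~\ref{asm} hold and let $R>0$.
\begin{enumerate}
\item If $0<s<1/\varkappa$, there is a constant $C$, independent of $t_0$ and $u_0$, such that the entropy solution of \eqref{eq:cl} satisfies
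\begin{equation}\label{eq:main}
\int_{t_0}^T\int_{|x|<R}|u(t,x+y)-u(t,x)|\,dx\,dt\le C|y|^s\qquad\text{for }|y|\le1 .
\end{equation}
In particular, $u\in L^1(t_0,T;W^{s,1}_{\rm loc}(\R^d))$ for all $s<1/\varkappa$.
\item If $s>1/\varkappa$, there is no such constant. For $\varkappa=\infty$ this applies to every $s>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. By the finite speed of propagation, we may assume that $u_0$ is periodic with a large fixed period. By the $L^1$-contraction, we may assume that it is of bounded variation, provided that the constant does not depend on the variation. Put $\Omega(r)=\int_{t_0}^T\omega(r,t)\,dt$.

Choose $\eps>0$ with $(1-2\eps)/\varkappa-\eps\ge s$, and an integer $I>I_0$ with $\eps I\ge4$. Let $r$ be small. We may assume that $t_0+r^s<T$, since otherwise $\Omega(r)\lesssim r^s$. Divide $(t_0+r^s,T)$ into $O(r^{-\eps})$ intervals $(t_l,t_{l+1})$ of length at most $r^\eps$.

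On each interval, replace the coefficients $b_n$ by their Taylor polynomials of degree $I-1$ at $t_l$. By Rem.~\ref{rem:width}, the new flux satisfies \eqref{eq:width}. Let $v$ be the solution for this flux whose datum at $t_l$ is $u(t_l)$ mollified at the scale $r^3$. By \eqref{eq:stab} and the monotonicity of $\omega$ in time,
\[
\|u(t)-v(t)\|_{L^1}\lesssim\omega(r^3,t_l)+r^{\eps I-3}\lesssim r^{-s}\Omega(r^3)+r .
\]
Apply Prop.~\ref{prop:poly} to $v$ and sum over the intervals. This gives $\Omega(r)\lesssim r^s+r^{-s}\Omega(r^3)$. Hence $\Lambda(r)=r^{-s}\Omega(r)$ satisfies
\[
\Lambda(r)\le C+Cr^s\Lambda(r^3),
\]
where $C$ does not depend on the variation of $u_0$. The function $\Lambda$ is bounded because $u_0\in BV$ and $s<1$. It follows that $\Lambda\le2C$ on $(0,r_0]$ for a small $r_0$ independent of $u_0$. This proves \eqref{eq:main}.

\smallskip
2. We use oscillating solutions, as in \cite{DW,Jun}. Choose $(t_*,\xi_*,k)$ with Newton distance larger than $1/s$, and let $h$ lie strictly between these two numbers. Separating $(h,h)$ from the Newton polygon gives $a,b>0$ with $a+b=1$ such that $ai+bj\ge h$ on the polygon. For small $\lambda>0$, put $L=\lambda^a$ and $\delta=\lambda^b$. By Taylor's formula,
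\[
|k\cdot\partial_t\partial_\xi\Phi(t,\xi)|\le C\lambda^{h-1}\qquad\text{for }|t-t_*|\le L,\ |\xi-\xi_*|\le\delta .
\]
Choose $t_0$ and $\xi_0$ with $t_*\in[t_0,t_0+L]\subset[0,T]$ and $\xi_*\in[\xi_0-\frac\delta2,\xi_0+\frac\delta2]\subset[-1,1]$. Let
\[
u_0(x)=\xi_0+\tfrac\delta2\sin(k\cdot x/r),\qquad r=C\lambda^h .
\]
The solution depends only on $t$ and $k\cdot x$. For $t\le t_0+L$, the derivative of the characteristic map in this variable differs from $1$ by at most $C\lambda^{h-1}L\delta/(2r)=\frac12$. So the solution remains classical on this interval. It has period $2\pi r$, oscillation $\delta$, and Lipschitz constant at most $\delta/r$.

Averaging over $y=\sigma k$, $0<\sigma<2\pi r$, shows that the left-hand side of \eqref{eq:main} is $\gtrsim L\delta=\lambda$ for one such $y$. The right-hand side is $\lesssim\lambda^{sh}$. Since $sh>1$, \eqref{eq:main} fails as $\lambda\to0$.
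\end{proof}

\begin{remark}
By the $L^1$-contraction, \eqref{eq:main} implies that $u(t)\in W^{s,1}_{\rm loc}$ for every $t>t_0$ and $s<1/\varkappa$, with a bound of order $(t-t_0)^{-1}$. The sharpness in Thm.~\ref{thm:main} concerns the time-integrated estimate, taken from the initial time. We do not claim that the exponent is optimal at a fixed later time for every nonautonomous flux.
\end{remark}

\section{Examples}\label{sec:ex}
\subsection{Autonomous fluxes}
If $f$ does not depend on $t$, only the pairs $(1,j)$ occur. Hence
\[
\varkappa=\max_{\xi,k}\ \min\{j\ge1:k\cdot f^{(j+1)}(\xi)\ne0\}.
\]
This is the reciprocal of the best exponent $\alpha$ in \eqref{eq:alpha}. So Thm.~\ref{thm:main} proves the conjecture of \cite{LPT} for polynomial fluxes. For the Burgers flux $\partial_uf=(u,u^2,\dots,u^d)$ it gives every $s<1/d$, compared with $s<1/(d+2)$ in \cite{TT}.

\subsection{Improvement by the time dependence}
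Let $d=2$ and $\partial_uf=(u,u^n+tu)$ with $n\ge2$. Every frozen flux has $\alpha=1/n$. If $k_2=0$, the Newton polygon contains $(1,1)$. If $k_2\ne0$, it contains $(2,1)$ and $(1,n)$. These two points generate it at $\xi=0$ when $k$ is parallel to $(-t,1)$. The segment between them meets the diagonal at $2-1/n$. The optimal exponent is therefore
\[
\frac1\varkappa=\frac n{2n-1},
\]
which stays above $\frac12$ as $n\to\infty$.

\subsection{Linear drift and forcing}
Consider
\[
\partial_tu+B(t)x\cdot\nabla u+\Div_xf(t,u)=q(t),
\]
with a smooth matrix $B$ and a smooth force $q$. Let $\Psi'=B\Psi$ with $\Psi(0)=\mathrm{Id}$, and let $G'=q$. Then $v(t,y)=u(t,\Psi(t)y)-G(t)$ solves \eqref{eq:cl} with the flux $\Psi(t)^{-1}f(t,v+G(t))$. So Thm.~\ref{thm:main} applies.

An example is the segregation model of \cite{GT} in a linear shear,
\[
\partial_tu+x_2\partial_{x_1}u+\partial_{x_2}(u^2-u)=0 .
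\]
The transformed flux is $(-t,1)(v^2-v)$. It violates \eqref{eq:alpha} at every time and for every $\alpha>0$. Nevertheless, each Newton polygon contains $(1,1)$ or $(2,1)$, and $\varkappa=2$. The optimal exponent in \eqref{eq:main} is $\frac12$.

\section{Conclusion}\label{sec:con}
We have determined the optimal time-integrated regularity of bounded entropy solutions for all fluxes that are polynomial in the unknown and smooth in time, in every dimension. The exponent is the reciprocal of a Newton distance, in which derivatives of the phase in $t$ and in $u$ enter symmetrically.

We have not treated the endpoint $s=1/\varkappa$, fluxes that are not polynomial in $u$, or a dependence on $x$ beyond a linear drift. For a general dependence on $x$, the lifted space variables no longer commute. The last variable then need not lie in the span of directions like $h(t)$, and Step~3 in the proof of Thm.~\ref{thm:flat} would require a new argument.

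\appendix
\section{Appendix}
\begin{proof}[Proof of Lem.~\ref{lem:DG}]
By \eqref{eq:comp}, the product $p\cdot p'=\Theta(p,1,1)p'$ makes $\R\times E\times\R$ a homogeneous group. Its dilations are $\Theta(0,0,\lambda,\lambda^2)$, and its homogeneous dimension is $\mathsf Q=3+\sum_\Sigma(2i+j)$. The fields $X$ and $Y=\partial_\xi$ are left-invariant and generate the Lie algebra. By H\"ormander's theorem \cite{Hor}, the operator $\mathcal L=X-Y^2$ and its transpose are hypoelliptic. Both are homogeneous of degree $2<\mathsf Q$.

Folland's theorem \cite[Thm.~2.1 and Cor.~2.8]{Fol} then provides a kernel $\mathsf K$, homogeneous of degree $2-\mathsf Q$ and smooth away from the origin, such that $w=(\mathcal Lw)*\mathsf K$ for all compactly supported distributions $w$. Suppose that $\mathcal Lw=\nu_0+Y\nu_1$, where $w$ and the measures $\nu_0,\nu_1$ are supported in a fixed compact set. Then $w=\nu_0*\mathsf K+\nu_1*\mathsf K'$, with $\mathsf K'$ homogeneous of degree $1-\mathsf Q$. Both kernels are locally in $L^r$ for some $r>1$. Hence
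\begin{equation}\label{eq:gain}
\|w\|_{L^r}\lesssim\|\nu_0\|+\|\nu_1\|,
\end{equation}
and bounded sets of measures give relatively compact sets of functions $w$ in $L^1$.

Take $w=\psi(z)\vartheta(\xi)\chi$. Here $\psi$ is a cutoff in $B_1$, and $\vartheta$ is smooth and nondecreasing, with $\vartheta=0$ for $\xi\le a'$ and $\vartheta=1$ for $\xi\ge a''$. Then
\[
\nu_0=\vartheta\chi X\psi-\psi\vartheta'm,\qquad\nu_1=\psi\vartheta m-\psi Y(\vartheta\chi).
\]
For $a'\ge-M-2$, formula \eqref{eq:m} gives
\[
\|\nu_0\|+\|\nu_1\|\le C_M\|\psi\|_{C^1}\,|\{u>a'\}\cap\operatorname{supp}\psi| .
\]
With $M=1$, $a'=-2$ and $a''=-1$, this proves the compactness of $\cS$.

For the second claim we may assume that $a\ge-M$. Put $a_n=a+\gamma(1-2^{-n})$, $r_n=\frac12+2^{-n-1}$ and $v_n=|\{u>a_n\}\cap B_{r_n}|$. Take $a'=a_n$ and $a''=\frac12(a_n+a_{n+1})$, and let $\psi$ be supported in $B_{r_n}$ and equal to $1$ on $B_{r_{n+1}}$. Then \eqref{eq:gain} yields $v_{n+1}\le C^{n+1}v_n^r$, with $C=C(M,\gamma)$. Hence $v_n\to0$ if $v_0$ is small. The bound from below follows in the same way, with $1-\chi$ in place of $\chi$.
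\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:order}]
The maximum $w$ of finitely many solutions is a subsolution; compare \cite{Sil}. Indeed, by the comparison principle, $w(t+\tau)$ lies locally below the solution started from $w(t)$. Summing the entropy inequalities of these solutions over a partition of the time interval, and letting $\tau\to0$, gives the entropy inequality for $w$. Likewise, a finite minimum of solutions is a supersolution. Moreover, a weak solution that is a subsolution or a supersolution is a solution.

The identity $\mu[u_k,u_l]=0$ says that $\max(u_k,u_l)$ and $\min(u_k,u_l)$ are weak solutions. Hence they are solutions. Suppose that $w=\max(u_1,\dots,u_l)$ is a solution. Then
\[
\min(w,u_{l+1})=\max_{k\le l}\ \min(u_k,u_{l+1})
\]
is a supersolution by the left-hand side and a subsolution by the right-hand side. So it is a solution. Since $F(\max(a,b))+F(\min(a,b))=F(a)+F(b)$ for every function $F$, the function $\max(w,u_{l+1})$ is a weak solution, and hence a solution.

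By induction and symmetry, the maximum and the minimum of every subfamily are solutions. The $l$-th largest value is a maximum of such minima and also a minimum of such maxima. It is therefore both a subsolution and a supersolution.
\end{proof}

\end{document}
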